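# A backward stable parallel method for arithmetic expressions and Riccati recursions: Counting eigenvalues in logarithmic time

Claude

*Autonomous unpublished manuscript*

**Abstract.** A deterministic method is given for evaluating any arithmetic expression with $n$ inputs, divisions included, using $O(n)$ floating-point operations and $O(\log n)$ parallel steps. It returns every intermediate value. Each operation holds exactly after its operands are changed by a relative amount $O(u)$, where $u$ is the unit roundoff and the constant depends on neither $n$ nor the data. The Sturm count of a symmetric tridiagonal matrix can therefore be computed in logarithmic time with the componentwise backward error of the sequential recurrence. A normwise counterpart is proved for matrix Riccati recursions of fixed dimension.

## 1 Introduction

Bisection is one of the most reliable ways of finding the eigenvalues of a symmetric tridiagonal matrix. If $T$ has diagonal entries $a_1,\dots,a_n$ and off-diagonal entries $b_1,\dots,b_{n-1}$, then the number of its eigenvalues below a shift $\lambda$ is the number of negative terms in the sequence

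$$d_1=a_1-\lambda,\qquad d_i=(a_i-\lambda)-b_{i-1}^2/d_{i-1}.\tag{1}$$

Individual terms may be very inaccurate in floating-point arithmetic. Nevertheless, Kahan (1966) shows that the computed count is exact for a matrix whose off-diagonal entries differ from those of $T$ by a few rounding errors. This property is what allows bisection to find all singular values of a bidiagonal matrix to high relative accuracy (Demmel and Kahan, 1990).

Recurrence (1) takes a number of consecutive steps proportional to $n$. Each step is a linear fractional map, so the steps can instead be combined in logarithmic time by multiplying $2\times2$ matrices (Stone, 1973; Swarztrauber, 1993). Demmel (1992, 1993) raises the stability of this parallel prefix approach as an open question, and as an example of an apparent conflict between parallelism and accuracy. Mathias (1995) shows that the approach is unstable. The problem that remains is whether some other method of logarithmic depth has Kahan's guarantee.

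Several parallel alternatives are available. Cyclic reduction (Hockney, 1965) is reliable for diagonally dominant matrices, but $T-\lambda I$ is usually indefinite. Bar-On (1996) develops parallel eigenvalue methods from the interlacing properties of submatrices. Structured orthogonal factorizations (Wright, 1992) solve the associated linear systems with a small normwise backward error, which does not protect small entries. We know of no earlier method of logarithmic depth that gives a componentwise backward error of order $u$ in (1).

The same question arises for any arithmetic expression. Brent (1974) shows that every expression can be restructured to have logarithmic depth, and Brent (1973) discusses rounding errors when there are no divisions. With divisions the restructuring again multiplies $2\times2$ matrices, and it inherits their instability. Related reorderings are used to run Riccati recursions in parallel over time (Särkkä and García-Fernández, 2021).

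This article makes three contributions. First, it gives a stable form of Brent's theorem. Any expression can be evaluated with linear work, logarithmic depth and a backward error of $O(u)$ in every operation. Only the working precision is used, and no condition is placed on the signs or the conditioning of the data. Second, it gives a normwise result of the same kind for matrix Riccati recursions. Third, it settles the counting problem above, and obtains stable parallel versions of the differential qd transform and of two-sided tridiagonal elimination.

Section 2 presents the method for expressions and Section 3 treats matrix recursions. Section 4 examines two small examples, Section 5 gives the applications to tridiagonal matrices, and Section 6 concludes. The proofs are collected in the appendix.

## 2 Arithmetic Expressions in Floating-Point Arithmetic

We use the standard model

$$\mathrm{fl}(a\circ b)=(a\circ b)(1+\epsilon),\qquad |\epsilon|\le u,\qquad \circ\in\{+,-,\times,/\},$$

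without overflow or underflow. Comparisons and changes of sign are exact, and count as operations. The *depth* of a program is its number of parallel steps.

To avoid exact cancellation, let $a\boxplus b$ equal $\mathrm{fl}(a+b)$ when this is nonzero, and $\mathrm{fl}(ua)$ otherwise. Then $a\boxplus b\ne0$ unless $a=b=0$, and

$$|a\boxplus b-(a+b)|\le 2u(|a|+|b|).\tag{2}$$

An *expression* is a binary tree whose internal nodes are labelled with $+,-,\times$ or $/$, and whose $n$ leaves hold floating-point inputs. Inputs are nonzero, except that an operand of $+$ or $-$ may be zero if the other operand is an internal node.

An *$\varepsilon$-evaluation* assigns its input to each leaf and a nonzero floating-point number $X_\nu$ to each internal node $\nu$, as follows. If $\nu$ has operation $\circ$ and children $\nu'$ and $\nu''$, then

$$X_\nu=\big(X_{\nu'}(1+\epsilon')\big)\circ\big(X_{\nu''}(1+\epsilon'')\big),\qquad |\epsilon'|,|\epsilon''|\le\varepsilon.\tag{3}$$

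This is the usual description of sequential evaluation on a machine without a guard digit (Higham, 2002, Section 2.4). A factor attached to a sum or difference can be passed to both operands, and a factor attached to a product or quotient can be passed to the first operand. The value at the root is therefore exact after an input at distance $h$ from the root is multiplied by at most $h$ factors from $[1-\varepsilon,1+\varepsilon]$.

### 2.1 Links

Along a path in the tree, the value $y$ at the top is a linear fractional function of the value $x$ at the bottom. We store such a relation as a *link* $L=(\sigma,\tau,\alpha,\beta,\gamma)$, which stands for

$$(x^\sigma+\alpha)(y^\tau+\beta)=\gamma.\tag{4}$$

Here $\sigma,\tau\in\{1,-1\}$, and $\alpha,\beta,\gamma$ are floating-point numbers with $\gamma\neq0$. The link is *proper* if

$$|\alpha\beta|\le2|\alpha\beta-\gamma|.\tag{5}$$

A single operation with a known second operand $t$ is represented exactly by one of the *elementary* links in Table 1. All of them are proper.

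| $y$ | $\sigma$ | $\tau$ | $\alpha$ | $\beta$ | $\gamma$ |
|---|---|---|---|---|---|
| $x\pm t$ | $1$ | $-1$ | $\pm t$ | $0$ | $1$ |
| $t-x$ | $1$ | $-1$ | $-t$ | $0$ | $-1$ |
| $xt$ | $-1$ | $1$ | $0$ | $0$ | $t$ |
| $x/t$ | $1$ | $-1$ | $0$ | $0$ | $t$ |
| $t/x$ | $1$ | $1$ | $0$ | $0$ | $t$ |

*Table 1: The elementary links.*

A list of real numbers $A_j$ is *$\delta$-balanced* if $|\sum_j A_j|\le\delta\sum_j|A_j|$. A *$\delta$-solution* of $L$ is a quadruple $(x,v,w,y)$ of nonzero floating-point numbers for which the three lists

$$(v,\,-x^\sigma,\,-\alpha),\qquad (w,\,-y^\tau,\,-\beta),\qquad (vw,\,-\gamma)$$

are $\delta$-balanced. We call $x$ its input and $y$ its output. For any $x\ne0$, an $O(u)$-solution is given by

$$v=\mathrm{fl}(x^\sigma)\boxplus\alpha,\qquad w=\mathrm{fl}(\gamma/v),\qquad y=\mathrm{fl}\big((w\boxplus(-\beta))^\tau\big).\tag{6}$$

### 2.2 Evaluation

The method uses two procedures, each of which takes a bounded number of operations.

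*Composition* (Lemma A.3) replaces two consecutive links by one proper link. It can later expand a solution of that link into matching solutions of the original two. Each expansion multiplies the tolerance $\delta$ by a constant.

*Refreshing* (Lemma A.4) returns the tolerance to a fixed multiple of $u$, at the price of moving the input and output slightly. To stop these movements from accumulating, the first and last operations of every subpath are split off before the subpath is divided further.

Algorithm 1 evaluates one path. It takes a starting value $x\ne0$, elementary links $e_1,\dots,e_m$ and positive integer weights $s_1,\dots,s_m$.

**Algorithm 1.**

1. Split $[1,m]$ recursively. For an interval $I=[a,b]$, let $c$ be the least index such that $s_a+\dots+s_c$ is at least half the weight of $I$. The *pieces* of $I$ are the singletons $\{a\},\{c\},\{b\}$, which may coincide, and the open intervals $(a,c)$ and $(c,b)$, if they are nonempty. Only the open intervals are split further.
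2. Working upwards, form a proper link $L_I$ for each interval $I$ by composing the links of its pieces in order. The link of a singleton $\{i\}$ is $e_i$.
3. Use (6) to obtain a solution of $L_{[1,m]}$ with input $x$.
4. Working downwards, for each interval $I$,
   - (a) expand the solution of $L_I$ into solutions for its pieces;
   - (b) for each singleton $\{i\}$, return the output of its solution as $X_i$;
   - (c) for each open interval, refresh its solution and pass it down.

For a general tree we use the heavy path decomposition and weighted splitting of Sleator and Tarjan (1983). The *size* of a node is the number of leaves below it. Each internal node is joined to a child of largest size, and its other child is called its *side child*. This divides the tree into paths, each of which starts at a leaf.

**Algorithm 2.** Run Algorithm 1 on every path that contains an internal node. For the $i$th internal node of a path, $t$ is the computed value of its side child and $s_i$ is the size of that child. Perform each operation as soon as its data are available.

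As in Brent (1974), the schedule depends only on the shape of the expression and is fixed in advance.

**Theorem 1.** *There are absolute constants $C$ and $u_0>0$ such that, for $u\le u_0$, Algorithm 2 returns a $Cu$-evaluation of any expression with $n\geq 2$ inputs. It uses $O(n)$ operations and has depth $O(\log n)$.*

The orders of the work and depth are optimal, because the result can depend on all $n$ inputs.

## 3 Matrix Riccati Recursions

Consider the recursion

$$P_i=(A_iP_{i-1}+B_i)(C_iP_{i-1}+D_i)^{-1},\qquad M_i=\begin{pmatrix}A_i&B_i\\C_i&D_i\end{pmatrix},$$

where $M_i$ is an invertible $k\times k$ matrix. If $S_i$ is the column space of $\binom{P_i}{I}$, then the recursion reads $S_i=M_iS_{i-1}$. We work with the subspaces, which remain meaningful when the inverse fails to exist.

In this section the arithmetic is binary with rounding to nearest, so that a bounded number of operations can be carried out exactly at bounded cost.

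**Theorem 2.** *Fix $1\le p<k$, and let $u$ be sufficiently small in terms of $k$. Suppose that we are given invertible floating-point matrices $M_1,\dots,M_n$ and a floating-point basis of a $p$-dimensional subspace $S_0\subset\mathbb R^k$. Then floating-point bases of subspaces $S_1,\dots,S_n$ can be computed, with $O(n)$ operations and depth $O(\log n)$, such that*

$$S_i=(I+E_i)M_i(I+F_i)S_{i-1},\qquad \|E_i\|,\|F_i\|=O(u),\qquad i=1,\dots,n.$$

*The computed bases have bounded condition numbers. All constants depend only on $k$.*

No stability or definiteness is assumed, and the $M_i$ and their products may be arbitrarily ill conditioned. The perturbations are unstructured. In particular, they need not be symplectic when the $M_i$ are.

### 3.1 Computational Comparison

Table 2 compares the methods in the scalar case. The proposed method has the depth of the parallel prefix approach and, up to a constant, the backward error of sequential evaluation.

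| Method | Work | Depth | Satisfies (3) with $\varepsilon=O(u)$ |
|---|---|---|---|
| Sequential evaluation | $O(n)$ | up to $n-1$ | yes |
| Products of $2\times2$ matrices | $O(n)$ | $O(\log n)$ | no |
| Cyclic reduction, for (1) | $O(n)$ | $O(\log n)$ | no |
| Algorithm 2 | $O(n)$ | $O(\log n)$ | yes |

*Table 2: Cost and accuracy of methods for evaluating an expression.*

## 4 Analysis of Two Small Examples

Two examples show why both the factored form (4) and the choice of exponents are needed. Take IEEE double precision, so that $u=2^{-53}$, and put $t=2^{-56}$.

First, let $y=1+t/(x-1)$ with $x=1+2^{-28}$. This problem is well conditioned, and $y=1+2^{-28}$. The product of the three $2\times2$ matrices is

$$\begin{pmatrix}1&t-1\\1&-1\end{pmatrix}.$$

The entry $t-1$ rounds to $-1$, so the product returns $y=1$ and about half the digits are lost. The proper link $(x-1)(y-1)=t$ returns the exact answer.

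Second, let $y=1/(t+1/x)$ with $x=1$. Cyclic reduction corresponds to using (4) with $\sigma=\tau=1$ throughout. Here that gives

$$(x+1/t)(y-1/t)=-1/t^2,$$

which violates (5). Since $x+1/t$ rounds to $1/t$, all information about $x$ is lost. The proper link $(x^{-1}+t)y=1$ gives full accuracy.

## 5 Counting Eigenvalues and Solving Tridiagonal Problems

Recurrence (1) is an expression in the inputs $\mathrm{fl}(a_i-\lambda)$ and $\mathrm{fl}(b_i^2)$. Theorem 1 provides all the $d_i$ at once and with mutually consistent errors, which is what a count requires.

**Corollary 1.** *Let $T$ be symmetric tridiagonal with nonzero off-diagonal entries, and let $\lambda\ne a_1$. With $O(n)$ operations and depth $O(\log n)$, one can compute the exact number of eigenvalues below $\lambda$ of a symmetric tridiagonal matrix $\tilde T$ with*

$$\tilde a_i=a_i,\qquad \tilde b_i=b_i(1+O(u)).$$

Zero off-diagonal entries merely split $T$ into blocks.

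Demmel and Kahan (1990) show that multiplying each entry of an $n\times n$ bidiagonal matrix by a factor in $[\theta^{-1},\theta]$ changes each singular value by a factor of at most $\theta^{2n-1}$. Apply Corollary 1 to the associated $2n\times 2n$ tridiagonal matrix with zero diagonal. Each step of bisection for the singular values then takes logarithmic time and is correct to relative accuracy $O(nu)$, provided $nu\le1$.

The differential qd transform with shift $\lambda$ (Fernando and Parlett, 1994) maps $(q,e)$ to $(\hat q,\hat e)$. It can be written as

$$d_1=q_1-\lambda,\qquad r_i=1+e_i/d_i,\qquad d_{i+1}=q_{i+1}/r_i-\lambda,\tag{7}$$

followed by $\hat q_i=d_ir_i$ and $\hat e_i=e_iq_{i+1}/\hat q_i$ for $i<n$, and $\hat q_n=d_n$. In this form the recurrence is an expression, and its mixed relative stability is retained.

**Corollary 2.** *For nonzero $q_i$, $e_i$ and $\lambda$, the transform can be computed with $O(n)$ operations and depth $O(\log n)$. After relative changes of $O(u)$ in the entries of $(q,e)$ and of the computed $(\hat q,\hat e)$, the second is the exact transform of the first with shift $\lambda$.*

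Finally, consider the system $b_{i-1}x_{i-1}+a_ix_i+c_ix_{i+1}=f_i$. The two-sided elimination of Babuška (1972) combines a forward and a backward recurrence at each index. Theorem 1 gives a parallel version that needs neither pivoting nor diagonal dominance.

**Corollary 3.** *For a tridiagonal system with nonzero $a_i,b_i,c_i,f_i$, a vector $\hat x$ can be computed with $O(n)$ operations and depth $O(\log n)$ with the following property. Each $\hat x_i$ is the $i$th component of the exact solution of a nonsingular system whose data have relative errors $O(u)$. The perturbed system may depend on $i$.*

## 6 Conclusions

Logarithmic depth is compatible with backward stability for every arithmetic expression. In particular, the Sturm count keeps its componentwise guarantee when it is computed in parallel, and matrix Riccati recursions of fixed dimension have a normwise guarantee at each step.

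The constants have not been optimized and no timings are claimed. As with parallel prefix products, links for long paths can have very large or very small coefficients, so an implementation would carry their exponents separately.

## A Appendix

### A.1 Lemmas and Proofs

Throughout, $u\le\delta\le\delta_0$ for a sufficiently small absolute constant $\delta_0$, and implied constants are absolute. We write $A\doteq B+C$ if $(A,-B,-C)$ is $O(\delta)$-balanced, and $A\doteq B$ if $A=B(1+O(\delta))$.

Two facts are used repeatedly. First, an $O(\delta)$-balanced list stays so if all its terms are multiplied by a common number, or if each is multiplied by its own factor $1+O(\delta)$. Second, in a $\delta$-balanced list with $\delta\le1/3$, the modulus of any term is at most twice the sum of the other moduli. Any one term may therefore be left out of the error bound.

Every computation in Lemmas A.1–A.4 takes a bounded number of operations.

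**Lemma A.1 (pivoting).** *Given a link $L$ and $\tau'\in\{1,-1\}$, one can compute a proper link $L'$ with output exponent $\tau'$ that has the following property. From any $\delta$-solution $(x,v',w',y)$ of $L'$, one can compute an $O(\delta)$-solution $(x,v,w,y)$ of $L$.*

*Proof.* Let $L=(\sigma,\tau,\alpha,\beta,\gamma)$, $\xi=x^\sigma$ and $\eta=y^\tau$. Expanding (4) gives a polynomial in $\xi$ and $\eta$. The computed coefficients of $\xi^k\eta^l$ are

$$c_{11}=1,\qquad c_{10}=\beta,\qquad c_{01}=\alpha,\qquad c_{00}=\mathrm{fl}(\mathrm{fl}(\alpha\beta)-\gamma).$$

They satisfy

$$\gamma=c_{10}c_{01}(1+O(u))-c_{00}c_{11}(1+O(u)).\tag{8}$$

As $\gamma\neq0$, the two products in (8) are not both zero.

Choose $j\in\{0,1\}$ so that $\tau'=(2j-1)\tau$. Write $\bar\imath=1-i$ and $\bar\jmath=1-j$. Choose $i\in\{0,1\}$ so that $c_{ij}c_{\bar\imath\bar\jmath}$ is the product in (8) with the larger computed modulus. This product is nonzero. Put $\sigma'=(2i-1)\sigma$, and let $\alpha',\beta',\gamma'$ be the computed values of

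$$c_{\bar\imath j}/c_{ij},\qquad c_{i\bar\jmath}/c_{ij},\qquad (-1)^{i+j}\gamma/c_{ij}^2 .$$

Let $c=c_{\bar\imath\bar\jmath}/c_{ij}$ exactly. The choice of $i$ and (8) give

$$|\alpha'\beta'|\le(1+O(u))|c|,\qquad \alpha'\beta'-\gamma'=c(1+O(u)).\tag{9}$$

Thus $L'=(\sigma',\tau',\alpha',\beta',\gamma')$ is proper, and $|\gamma'|=O(|c|)$.

Now take a $\delta$-solution of $L'$, and put $\xi'=\xi^{2i-1}$ and $\eta'=\eta^{2j-1}$. We have

$$\eta'=w'-\beta'+O(\delta)(|w'|+|\beta'|),\qquad v'=\xi'+\alpha'+O(\delta)(|\xi'|+|\alpha'|).$$

Multiply the first equation by $v'$, use $v'w'\doteq\gamma'$, and substitute the second equation into $\beta'v'$. This gives

$$\eta'v'=\gamma'-\alpha'\beta'-\beta'\xi'+O(\delta)\big(|\gamma'|+|\alpha'\beta'|+|\beta'\xi'|\big).$$

By (9), it follows that $-\eta'v'\doteq\beta'\xi'+c$. The same argument applies with the input and output interchanged. Together with the defining relations of the solution, we obtain

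$$\begin{aligned}\eta'v'&\doteq\xi'\eta'+\alpha'\eta', &\qquad -\eta'v'&\doteq\beta'\xi'+c,\\ \xi'w'&\doteq\xi'\eta'+\beta'\xi', & -\xi'w'&\doteq\alpha'\eta'+c.\end{aligned}\tag{10}$$

Let $T_{kl}=c_{kl}\xi^k\eta^l$ and $m=c_{ij}\xi^{1-i}\eta^{1-j}$. Up to factors $1+O(u)$, multiplication by $m$ sends

$$\xi'\eta',\quad \alpha'\eta',\quad \beta'\xi',\quad c\qquad\text{to}\qquad T_{ij},\quad T_{\bar\imath j},\quad T_{i\bar\jmath},\quad T_{\bar\imath\bar\jmath},$$

respectively. In the first row of (10), use the left relation if $j=1$ and the right one if $j=0$. In the second row, choose in the same way according to $i$. The result is

$$\begin{aligned}(2j-1)m\eta'v'&\doteq T_{11}+T_{01}=\xi\eta+\alpha\eta,\\ (2i-1)m\xi'w'&\doteq T_{11}+T_{10}=\xi\eta+\beta\xi.\end{aligned}$$

Put $\rho=\xi^{1-i}\eta^{j-1}$, and let $v$ and $w$ be the computed values of

$$(2j-1)c_{ij}\,\rho\,v'\qquad\text{and}\qquad(2i-1)c_{ij}\,w'/\rho .$$

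They are nonzero. Dividing the two relations above by $\eta$ and $\xi$ gives $v\doteq\xi+\alpha$ and $w\doteq\eta+\beta$. Finally, $vw\doteq(-1)^{i+j}c_{ij}^2v'w'\doteq\gamma$. ∎

**Lemma A.2 (shifting).** *Let $L=(\sigma,1,\alpha,\beta,\gamma)$ and $L'=(\sigma,1,\alpha,\mathrm{fl}(\beta+t),\gamma)$. From a $\delta$-solution $(x,v,w,z)$ of $L'$, one can compute $y$ such that $y\doteq z+t$ and $(x,v,w,y)$ is an $O(\delta)$-solution of $L$.*

*Proof.* Put $A=\max(|z|,|t|)$ and $B=\max(|w|,|\beta|)$. The hypothesis gives

$$(w-\beta)-(z+t)=O(\delta)(A+B).$$

If $A\le B$, take $y=z\boxplus t$. Then $y\doteq z+t$ by (2), and $w-y-\beta=O(\delta)B$.

If $A>B$, take $y=w\boxplus(-\beta)$. Then $w\doteq y+\beta$ by (2), and $y-z-t=O(\delta)A$.

In both cases $y\neq0$, because $z$ and $w$ are nonzero. The other two lists in the definition of a solution are unchanged. ∎

**Lemma A.3 (composition).** *Given links $L_1$ and $L_2$, one can compute a proper link $L$ with the following property. From a $\delta$-solution of $L$ with input $x$ and output $z$, one can compute a number $y$ and $O(\delta)$-solutions $(x,v_1,w_1,y)$ of $L_1$ and $(y,v_2,w_2,z)$ of $L_2$.*

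*Proof.* The link $L_2=(\sigma_2,\tau_2,\alpha_2,\beta_2,\gamma_2)$ amounts to the substitutions

$$y^{\sigma_2}=v_2-\alpha_2,\qquad v_2=\gamma_2/w_2,\qquad w_2=z^{\tau_2}+\beta_2.$$

Make them in $L_1$ as follows.

1. Apply Lemma A.1 to obtain output exponent $\sigma_2$. Regard the result as a link between $x$ and $y'=y^{\sigma_2}$ with output exponent $1$.
2. Apply Lemma A.2 with $t=-\alpha_2$. This gives a link $(\sigma,1,\alpha,\beta,\gamma)$ between $x$ and $v_2$.
3. Replace it by $(\sigma,-1,\alpha,\mathrm{fl}(\beta/\gamma_2),\mathrm{fl}(\gamma/\gamma_2))$, which is a link between $x$ and $w_2$.
4. Apply Lemma A.1 to obtain output exponent $1$.
5. Apply Lemma A.2 with $t=\beta_2$. This gives a link between $x$ and $z'=z^{\tau_2}$. Regard it as a link between $x$ and $z$ with output exponent $\tau_2$.
6. Apply Lemma A.1, keeping this output exponent, and call the result $L$.

Given a solution of $L$, undo the steps in reverse order. Steps 6, 4 and 1 are undone by Lemma A.1, and Steps 5 and 2 by Lemma A.2. Passing from $z$ to $z'$, or from $y'$ to $y$, costs at most one rounding. To undo Step 3, replace $(x,v,w,w_2)$ by $(x,v,\mathrm{fl}(\gamma_2w),v_2)$, where $v_2=\mathrm{fl}(\gamma_2/w_2)$.

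The outcome is an $O(\delta)$-solution of $L_1$ with input $x$. Undoing Steps 5, 3 and 2 also gives

$$w_2\doteq z^{\tau_2}+\beta_2,\qquad v_2w_2\doteq\gamma_2,\qquad v_2\doteq y^{\sigma_2}+\alpha_2 .$$

Hence $(y,v_2,w_2,z)$ is an $O(\delta)$-solution of $L_2$. ∎

**Lemma A.4 (refreshing).** *There is an absolute constant $C_0$ with the following property. From a $\delta$-solution $(x,v,w,y)$ of a proper link, one can compute a $C_0u$-solution $(\hat x,\hat v,\hat w,\hat y)$ with $\hat x\doteq x$ and $\hat y\doteq y$.*

*Proof.* Put $\xi=\mathrm{fl}(x^\sigma)$ and $\eta=\mathrm{fl}(y^\tau)$. Call the input *small* if $|\xi|\le\mathrm{fl}(|v|/10)$, and the output *small* if $|\eta|\le\mathrm{fl}(|w|/10)$.

They cannot both be small. If they were, then $\alpha/v$ and $\beta/w$ would lie within $0.1+O(\delta)$ of $1$, so that $\alpha\beta/\gamma\in[0.8,1.22]$. This would give $2|\alpha\beta-\gamma|\le0.44|\gamma|<|\alpha\beta|$, contrary to (5). By symmetry, we may suppose that the output is not small.

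If the input is small, take $\hat x=x$ and $\hat v=\xi\boxplus\alpha$. Then

$$\hat v-v=O(\delta)(|v|+|\xi|)=O(\delta)|v|.$$

If the input is not small, take $\hat v=v$, $\hat\xi=v\boxplus(-\alpha)$ and $\hat x=\mathrm{fl}(\hat\xi^{\sigma})$. Then

$$\hat\xi-\xi=O(\delta)(|v|+|\xi|)=O(\delta)|\xi|.$$

In either case $\hat x\doteq x$ and $\hat v\doteq v$.

Now take $\hat w=\mathrm{fl}(\gamma/\hat v)$, $\hat\eta=\hat w\boxplus(-\beta)$ and $\hat y=\mathrm{fl}(\hat\eta^{\tau})$. Then $\hat w\doteq w$. Because the output is not small,

$$\hat\eta-\eta=O(\delta)(|w|+|\eta|)=O(\delta)|\eta|,$$

and so $\hat y\doteq y$.

In each of the three lists for the new quadruple, one term has been computed from the others with at most two roundings. The lists are therefore $C_0u$-balanced, with $C_0$ independent of $\delta$. ∎

### A.2 Proof of Theorem 1

*Accuracy.* Enlarge $C_0$, if necessary, so that $C_0\ge1$ and (6) gives a $C_0u$-solution. Consider one path.

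We claim that every interval receives a $C_0u$-solution of its link. This holds for $[1,m]$. Suppose that it holds for $I$. As $I$ has at most five pieces, at most four applications of Lemma A.3 give $C_1u$-solutions for them, where $C_1$ is an absolute constant. Choose $u_0$ so that $C_1u_0\le\delta_0$. Lemma A.4 then gives a $C_0u$-solution for each open piece, and moves its input and output by factors $1+O(u)$. The claim follows by induction, and every $e_i$ receives a $C_1u$-solution.

Expansion does not change the input or output of a solution, and singletons are never refreshed. The first singleton of an interval therefore has exactly the input that the interval received, and the last singleton has exactly its output. In particular, the input of $e_1$ is the value of the starting leaf, and $X_m$ is the output found in Step 3. Thus the value used as a side operand by another path is the value finally returned.

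Consider the smallest interval that contains both $i-1$ and $i$. These indices lie in adjacent pieces, and the output of the first piece equals the input of the second immediately after expansion. At least one of the two pieces is a singleton. The other is either a singleton or is refreshed once, after which its end value passes unchanged to its own end singleton. Hence the input of the solution of $e_i$ is $X_{i-1}(1+O(u))$.

For $y=x\pm t$ or $y=t-x$, Table 1 shows that a $C_1u$-solution satisfies the operation with residual $O(u)(|x|+|t|)$. Sharing this residual between the operands in proportion to their moduli gives (3). For products and quotients, the operation holds up to a factor $1+O(u)$, which also gives (3). The assumption on the inputs ensures that each path starts at a nonzero leaf, and that $t\neq0$ in every product and quotient.

*Work.* Every interval takes a bounded number of operations and removes at least one singleton. The total over all paths is $O(n)$.

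*Depth.* Let $K$ bound the number of steps needed to form one $L_I$ from its pieces, or to apply (6). We show by induction that the value at the top of a path is available by time $3K\log_2s$, where $s$ is the size of the top node. This is clear for $s=1$.

For $s>1$ we have $s=1+\sum_is_i$ and $s_i\le s/2$. Each open piece has at most half the weight of its interval. Index $i$ therefore lies in at most $1+\log_2(s/s_i)$ intervals. Side children are tops of paths, so Step 3 is complete by time

$$\max_i\big\{3K\log_2s_i+K(1+\log_2(s/s_i))+K\big\}\le3K\log_2s,$$

where we have used $\log_2(s/s_i)\ge1$. Step 4 then runs on all paths simultaneously and has depth $O(\log n)$. ∎

### A.3 Proof of Theorem 2

In this proof, constants may depend on $k$. We use the following result of Dekker (1971), Priest (1991) and Shewchuk (1997). In binary arithmetic with rounding to nearest, and without overflow or underflow, any fixed integer polynomial in floating-point numbers can be computed exactly as an unevaluated sum of boundedly many floating-point numbers. Its sign, and an approximation with relative error $O(u)$, can also be found. All of this takes a bounded number of operations.

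By carrying numerators and denominators separately, any bounded sequence of rational operations and comparisons can be performed exactly at bounded cost. Below, errors occur only where rounding is stated.

Call a matrix of full column rank *tame* if it and its pseudoinverse have norm $O(1)$. Every subspace has a tame basis that can be computed exactly. To find it, multiply any basis by the inverse of a $p\times p$ submatrix of largest absolute determinant. The result contains an identity submatrix, and its entries have modulus at most one by Cramer's rule.

Call subspaces $S$ and $S'$ *close* if $S'=(I+H)S$ with $\|H\|=O(u)$. This relation is symmetric and may be chained a bounded number of times. If $Z$ is tame and $\|Z'-Z\|=O(u)$, then their column spaces are close, with $H=(Z'-Z)Z^+$.

*Rounding a matrix.* We use a rank-revealing decomposition, as in Demmel et al. (1999). Exact elimination with complete pivoting writes an invertible matrix as $G=XDY$. Here $D$ is diagonal, and $X$ and $Y$ are permuted unit triangular matrices with entries of modulus at most one, so they are tame. Round the three factors entrywise, and store $\tilde G=\tilde X\tilde D\tilde Y$ in factored form. Then

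$$\tilde G=(I+E)G(I+F),\qquad I+E=\tilde X\tilde DD^{-1}X^{-1},\qquad I+F=Y^{-1}\tilde Y,\tag{11}$$

with $\|E\|,\|F\|=O(u)$.

*Rounding a subspace.* Given $\tilde G$ and an exactly known subspace $S$, we construct a floating-point matrix $\tilde B$ such that

$$\hat S=\operatorname{span}(\tilde Y^{-1}\tilde B)\ \text{ is close to } S,\qquad \tilde G\hat S\ \text{ is close to }\tilde GS.\tag{12}$$

Take tame bases $B_0$ of $\tilde YS$ and $B_1$ of $\tilde D\tilde YS$. Then $\tilde DB_0=B_1R$ for an invertible $p\times p$ matrix $R$. Factor $R=X'D'Y'$ by complete pivoting, and put $B=B_0Y'^{-1}$. Both $B$ and $\tilde DBD'^{-1}=B_1X'$ are tame.

Let $\tilde B$ be the entrywise rounding of $B$. Diagonal scaling preserves entrywise relative errors, so

$$\|\tilde B-B\|=O(u),\qquad \|\tilde D(\tilde B-B)D'^{-1}\|=O(u).$$

Multiplication by the tame matrices $\tilde Y^{-1}$ and $\tilde X$, respectively, proves (12).

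*The two passes.* Split $[1,n]$ as in Algorithm 1, with unit weights. The matrix of a singleton $\{i\}$ is $M_i$. Working upwards, let $G_I$ be the exact product of the matrices of the pieces of $I$. Store its rounding $\tilde G_I$ as the matrix of $I$.

Begin the downward pass by applying (12) to $\tilde G_{[1,n]}$ and $S_0$. An interval $I$ receives a floating-point matrix $\tilde B$, which defines $\hat S$. It recomputes $F$ in (11), and maps $(I+F)\hat S$ exactly through the matrices of its pieces. For a singleton $\{i\}$, it rounds a tame basis of the outgoing subspace and returns this as the basis of $S_i$. For an open piece, it applies (12) to the incoming subspace and passes the result down.

Each interval starts from boundedly many floating-point numbers, so its cost is bounded. The work is therefore $O(n)$ and the depth is $O(\log n)$.

By (11), the exact sequence of subspaces computed for $I$ begins close to $\hat S$ and ends close to $\tilde G_I\hat S$. Its first and last pieces are singletons. As in Section A.2, the subspace leaving $\{i-1\}$ and the subspace $U_i$ entering $\{i\}$ are separated by at most one use of (12) and one use of (11). The same holds for $S_0$ and $U_1$. Hence $U_i$ is close to $S_{i-1}$, and $S_i$ is close to $M_iU_i$. This is the assertion of the theorem. ∎

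### A.4 Proofs of the Corollaries

*Proof of Corollary 1.* Theorem 1 gives nonzero numbers that satisfy

$$d_1=\theta_1(a_1-\lambda),\qquad d_i=\theta_i(a_i-\lambda)-\phi_ib_{i-1}^2/d_{i-1},$$

with $\theta_i,\phi_i=1+O(u)$. Following Kahan (1966), put

$$\tilde d_i=d_i/\theta_i,\qquad \tilde b_{i-1}=b_{i-1}\sqrt{\phi_i/(\theta_i\theta_{i-1})}.$$

The $\tilde d_i$ satisfy (1) exactly for $\tilde T$, so they are the pivots of $\tilde T-\lambda I$. They have the same signs as the $d_i$. By Sylvester's law of inertia, the number of negative $d_i$ is the required count. It is found by a parallel sum. ∎

*Proof of Corollary 2.* Apply Theorem 1 to (7). Divide each computed $d_i$ by the error factor on its term $\lambda$, and each computed $r_i$ by the error factor on its term $1$. Each $q_i$ and $e_i$ occurs once in (7). The remaining error factors can therefore be absorbed into them, a bounded number into each.

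The rescaled $d_i$ and $r_i$ now satisfy (7) exactly for the perturbed inputs. The outputs are formed from boundedly many products and quotients of these quantities, so their relative errors are $O(u)$. ∎

*Proof of Corollary 3.* Starting from $d_1=a_1$, $g_1=f_1$, $d_n'=a_n$ and $g_n'=f_n$, apply Theorem 1 to

$$\begin{aligned}d_j&=a_j-b_{j-1}c_{j-1}/d_{j-1}, &\qquad g_j&=f_j-(b_{j-1}/d_{j-1})\,g_{j-1},\\ d_j'&=a_j-b_jc_j/d_{j+1}', & g_j'&=f_j-(c_j/d_{j+1}')\,g_{j+1}'.\end{aligned}$$

The recurrences on the left are evaluated first. The rounded quotients in parentheses then serve as inputs on the right. Compute $\hat x_n$ from $g_n/d_n$ and, for $i<n$, compute $\hat x_i$ from

$$\frac{g_i-c_ig_{i+1}'/d_{i+1}'}{d_i-b_ic_i/d_{i+1}'},\tag{13}$$

using $\boxplus$ for the two subtractions.

Fix $i$, and absorb the errors as follows.

- For $j\le i$, absorb the errors in the equation for $g_j$ into $f_j$ and $b_{j-1}$. Then absorb those in the equation for $d_j$ into $a_j$ and $c_{j-1}$.
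- For $j>i$, absorb the errors in the equation for $g'_j$ into $f_j$ and $c_j$. Then absorb those in the equation for $d_j'$ into $a_j$ and $b_j$.
- Absorb the errors in the numerator and denominator of (13) into $c_i$ and then $b_i$. This leaves an overall factor $1+O(u)$, which is absorbed by scaling the right-hand side. For $i=n$ only this last scaling is needed.

Every datum has changed by a relative amount $O(u)$. The computed quantities describe exact elimination from both ends of the perturbed system. All its pivots are nonzero, so that system is nonsingular and $\hat x_i$ is the $i$th component of its solution. ∎
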